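\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\Par}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mr}{Main Result}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On the reduction theory of semialgebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic subgroup of a semisimple group $G$ of any $\Q$-rank, and let $A\subset G$ be a semialgebraic set defined over the real algebraic numbers. We prove that finitely many rational subspaces determine, up to a sublinear error, how far nearly every point of $A$ lies in the cusps. This extends the subspace theorems of Schmidt, Faltings--W\"ustholz and Breuillard--de Saxc\'e from diagonal flows to arbitrary semialgebraic families of lattices. It follows that $A$ comes within sublinear distance of $\Gamma$ unless these subspaces prevent it. The proof also gives the exact growth exponent for the number of points of $\Gamma$ in a large class of semialgebraic regions.
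\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be the group of real points of a connected semisimple algebraic group over $\Q$, let $D=G/K$ be its symmetric space, and let $\Gamma$ be an arithmetic subgroup. Reduction theory divides $D$ into a central part, on which $\Gamma$ acts cocompactly, and regions attached to the rational parabolic subgroups \cite{Bo,Gr,Sa}. In $\Q$-rank $1$, Yasaki \cite{Ya} attaches an exhaustion function $f_P$ to each such subgroup $P$. The sets on which one $f_P$ is largest tile $D$, and the walls between the tiles form a spine $D_0$.

Each exhaustion function is semialgebraic, but there are infinitely many of them. On a Siegel set only finitely many become large. One would like to know how much of this finiteness survives on an arbitrary semialgebraic set. The question is already deep for $\SL_2(\Z)$. A geodesic ray with an irrational algebraic endpoint crosses infinitely many tiles, and the statement that it stays within sublinear distance of the spine is Roth's theorem.

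Answers are known for two kinds of sets. The first consists of orbits of diagonal flows. For the orbit of an algebraic point, the answer is the subspace theorem of Schmidt \cite{Sch}, in the form given by Faltings and W\"ustholz \cite{FW}. Kleinbock and Margulis \cite{KM} treat the orbit of almost every point of a non-degenerate manifold. Breuillard and de Saxc\'e \cite{BdS} unite these results for manifolds whose Zariski closure is defined over the algebraic numbers. The second kind consists of trajectories that behave like unipotent flows, such as polynomial trajectories \cite{Sh} and non-contracting o-minimal curves \cite{BX}.

In this paper, we give an answer for every semialgebraic set defined over the field $\F$ of real algebraic numbers. \emph{From now on, semialgebraic means semialgebraic over $\F$.} For $g\in\GL_n(\R)$, let $\|g\|$ be the larger of the operator norms of $g$ and $g^{-1}$. For a subspace $U\subset\Q^n$, let $|gU|$ be the covolume of $g(U\cap\Z^n)$. These covolumes play the role of the exhaustion functions for $\GL_n$. Choose a rational embedding $G\subset\SL_n(\R)$ with $\Gamma\subset\SL_n(\Z)$, and set
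\[
\|g\|_\Gamma=\min_{\gamma\in\Gamma}\|g\gamma\|.
\]
Up to additive and multiplicative constants, $\log\|g\|_\Gamma$ is the distance from $g^{-1}K$ to a spine, or to any other $\Gamma$-invariant cocompact subset of $D$.

\begin{mr}
Let $A\subset\GL_n(\R)$ be a semialgebraic set, and let $\mu$ be Hausdorff measure on $A$ in dimension $\dim A$. There are a finite set $\LL$ of non-zero subspaces of $\Q^n$ and constants $C,\theta>0$ with the following properties.
\begin{enumerate}
\item Let $0<\epsilon<1$ and let $T$ be sufficiently large. Outside a set of measure at most
\[
T^{-\theta\epsilon}\,\mu\{g\in A\mid T/C\le\|g\|\le CT\},
\]
every $g\in A$ with $T/2\le\|g\|\le2T$ admits a flag $0=U_0\subsetneq U_1\subsetneq\dots\subsetneq U_q=\Q^n$, with $U_1,\dots,U_q\in\LL$, such that
\[
|gv|\ge T^{-\epsilon}\nu_i\quad\text{for all $v\in\Z^n\setminus U_{i-1}$,}\qquad
\nu_i=\biggl(\frac{|gU_i|}{|gU_{i-1}|}\biggr)^{1/\dim(U_i/U_{i-1})}.
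\]
The successive minima of $g\Z^n$ then equal the $\nu_i$, up to factors $T^{O(\epsilon)}$.
\item Suppose $A\subset G$. Then $A$ contains a sequence $g_j\to\infty$ with $\|g_j\|_\Gamma=\|g_j\|^{o(1)}$ if and only if it contains a sequence $g_j\to\infty$ with $|g_jU|\ge\|g_j\|^{-o(1)}$ for all $U\in\LL$.
\end{enumerate}
\end{mr}

The method also counts points of $\Gamma$. Consider a region in $G$ given by $\|g\|\le T^{a_1}$ and finitely many inequalities $h_i(g)\le T^{a_i}$. Here $h_i(g)$ may be the length of $gv$ for an algebraic vector $v$ in a representation of $G$, or $\inf_{x\in A}\|gx^{-1}\|$ for a semialgebraic set $A$, or a product or quotient of such functions. Theorem~\ref{thm:count} shows that, for $a$ outside finitely many hyperplanes, the number of points of $\Gamma$ in the region has the same growth exponent as the volume of the part where $|gU|\ge1/2$ for all $U$ in a fixed finite set. The exponent is a piecewise linear function of $a$ with rational coefficients. For norm balls and other well-rounded regions, much more precise asymptotic formulas are known \cite{DRS,EM,GN}. No such regularity is assumed here.

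The closest earlier work is \cite{BdS}, which proves a form of (1) for the sets $\{a_tL\mid L\in M\}$, where $a_t$ is a diagonal flow and $M$ is a fixed manifold. The idea of combining quantitative non-divergence with the subspace theorem in exterior powers comes from that paper. The use of resolution of singularities to compute volume exponents is also standard \cite{CLT}. The new point is that no flow is needed. After resolution, $A$ splits into dyadic boxes, whose diameters in the group need not be bounded. The supremum of $|gw|$ over a box is nevertheless comparable to a weighted maximum of finitely many \emph{fixed} algebraic linear forms in $w$, and the subspace theorem applies to those forms.

The result has limits. We use the subspace theorem rather than reprove it, so the threshold for $T$ is ineffective. We obtain sublinear distance to the spine, not bounded distance. Neither the exceptional set in (1) nor the restriction to $\F$ can be dropped.

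Sections~\ref{sec:background} and \ref{sec:definitions} fix notation and state the theorems that we quote. Section~\ref{sec:resolution} constructs the boxes and the linear forms, and Section~\ref{sec:properties} estimates the first minimum on a box. Part (1) is proved in Section~\ref{sec:flag}. Section~\ref{sec:arithmetic} contains part (2), its counterpart for the tiling of \cite{Ya}, and the counting theorem. Section~\ref{sec:examples} gives examples.

\section{Notation and background}\label{sec:background}

We write $X\ll Y$ if $X\le CY$ for a constant $C$ that depends only on the fixed data, and $X\asymp Y$ if $X\ll Y\ll X$. A subscript indicates further dependence. For standard facts on semialgebraic sets we refer to \cite{BCR}.

\subsection{Lattices}
Give $\R^n$ and its exterior powers their standard Euclidean norms. For a subspace $U\subset\Q^n$ of dimension $k$, let $w_U\in\bigwedge^k\Z^n$ be the wedge product of a basis of $U\cap\Z^n$. Then $|xU|=|xw_U|$ for $x\in\GL_n(\R)$. The zero subspace has covolume $1$.

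Let $\lambda_1(x)\le\dots\le\lambda_n(x)$ be the successive minima of $x\Z^n$. We use two facts from the geometry of numbers \cite[Chapter VIII]{Ca}. By Minkowski's second theorem, the product of the successive minima of a lattice is comparable to its covolume. By Mahler's transference theorem, the dual of $x\Z^n$ contains $n$ independent vectors of length $\ll1/\lambda_1(x)$.

\subsection{Arithmetic groups}
The following is a standard quantitative form of Mahler's compactness criterion.

\begin{lem}\label{lem:mahler}
For $g\in G$ we have $\lambda_1(g)^{-1}\le\|g\|_\Gamma\ll\lambda_1(g)^{1-n}$.
\end{lem}

\begin{proof}
The first inequality is clear. Let $S$ be a maximal $\Q$-split torus of $G$. By reduction theory \cite[\S\S12--15]{Bo}, we can write $g=bac\gamma$, where $b$ lies in a fixed compact set, $a\in S(\R)^0$, $c$ lies in a fixed finite set of rational points, and $\gamma\in\Gamma$. Then $\|g\|_\Gamma\ll\|a\|$ and $\lambda_1(g)\asymp\lambda_1(a)$. The torus $S$ is diagonal in a fixed basis of $\Q^n$. If $e\le1$ is the least eigenvalue of $a$, then $\lambda_1(a)\ll e$. Since $\det a=1$, we also have $\|a\|\ll e^{1-n}$.
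\end{proof}

\subsection{Non-divergence and the subspace theorem}
For a ball $b\subset\R^l$, let $Rb$ be the concentric ball with $R$ times the radius, and let $b_\C\subset\C^l$ be the complex ball with the same center and radius. A continuous function $u\ge0$ is \emph{$(C,\theta)$-good} on $b$ if
\[
\Leb\{s\in b'\mid u(s)<\delta\sup\nolimits_{b'}u\}\le C\delta^\theta\Leb(b')
\]
for every ball $b'\subset b$ and every $\delta>0$.

The first theorem is Brudnyi's Remez inequality, applied to the plurisubharmonic function $\log|\Phi|$.

\begin{thm}[{\cite[Theorem 1.2]{Br}}]\label{thm:brudnyi}
Given $l$ and $M$, there are $C,\theta>0$ with the following property. Let $b\subset\R^l$ be a ball, and let $\Phi$ be a non-zero vector-valued holomorphic function on a neighborhood of the closure of $8b_\C$. If $\sup_{8b_\C}|\Phi|\le M\sup_b|\Phi|$, then $|\Phi|$ is $(C,\theta)$-good on $b$.
\end{thm}

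The second is Kleinbock's refinement of the estimate in \cite{KM}. The case of general $\rho$ follows from the case $\rho\le 1$ by scaling $x$.

\begin{thm}[{\cite[Theorem 2.2]{Kl}}]\label{thm:km}
Let $b\subset\R^l$ be a ball, let $x:3^nb\to\GL_n(\R)$ be continuous, and let $\rho>0$. Suppose that for every non-zero subspace $U\subset\Q^n$, the function $s\mapsto|x(s)U|$ is $(C,\theta)$-good on $3^nb$ and has supremum at least $\rho^{\dim U}$ on $b$. Then
\[
\Leb\{s\in b\mid\lambda_1(x(s))<\delta\rho\}\le C'\delta^\theta\Leb(b)\quad\text{for $0<\delta\le1$,}
\]
where $C'$ depends only on $C$, $l$ and $n$.
\end{thm}

\begin{thm}[\cite{Sch}]\label{thm:schmidt}
Let $d\ge2$ and $\eta>0$, and let $\ell_1,\dots,\ell_d$ be independent linear forms on $\R^d$ with coefficients in $\F$. The non-zero $w\in\Z^d$ with $\prod_i|\ell_i(w)|<|w|^{-\eta}$ lie in finitely many proper subspaces of $\Q^d$.
\end{thm}

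\section{Main definitions}\label{sec:definitions}

We will pass to quotient lattices, so we work with maps into $\GL_n(\R)$ rather than with subsets.

\begin{defn}\label{defn:family}
A \emph{family of lattices of rank $n$} consists of
\begin{enumerate}
\item a semialgebraic set $A$ and a semialgebraic map $x:A\to\GL_n(\R)$;
\item positive semialgebraic functions $h_1,\dots,h_r$ on $A$, with $\|x\|\ll h_1$;
\item a measure $\mu$ on $A$ with a positive semialgebraic density with respect to Hausdorff measure in dimension $m=\dim A$.
\end{enumerate}
For $t\in\R_{>0}^r$ and $C\ge1$, the \emph{shell} $A(t,C)$ is the set of $p\in A$ such that $t_i/C\le h_i(p)\le Ct_i$ for all $i$.
\end{defn}

Let $\LL$ be a finite non-empty set of non-zero subspaces of $\Q^n$. For $x\in\GL_n(\R)$, set
\[
\lambda_\LL(x)=\min_{U\in\LL}|xU|^{1/\dim U}.
\]
Minkowski's theorem gives $\lambda_1(x)\ll\lambda_\LL(x)$. Most of our work goes into reversing this inequality.

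\begin{defn}\label{defn:regular}
Let $0<\delta\le1$. A matrix $x\in\GL_n(\R)$ is \emph{$(\LL,\delta)$-regular} if there is a flag $0=U_0\subsetneq\dots\subsetneq U_q=\Q^n$, with $U_1,\dots,U_q\in\LL$, such that for every $i$,
\[
\dist\bigl(xv,\,x(U_{i-1}\otimes\R)\bigr)\ge\delta\nu_i\quad\text{for all $v\in\Z^n\setminus U_{i-1}$.}
\]
Here $\nu_i=(|xU_i|/|xU_{i-1}|)^{1/\dim(U_i/U_{i-1})}$.
\end{defn}

For such a matrix,
\begin{equation}\label{eq:minima}
\delta\nu_i\le\lambda_j(x)\ll\delta^{1-n}\nu_i\quad\text{whenever $\dim U_{i-1}<j\le\dim U_i$.}
\end{equation}
The lower bound holds because $j$ independent vectors cannot all lie in $U_{i-1}$. The upper bound follows from the lower bounds, since $\prod_j\lambda_j(x)\ll|\det x|=\prod_i\nu_i^{\dim(U_i/U_{i-1})}$.

\section{Covolumes via resolution of singularities}\label{sec:resolution}

Fix a family of lattices. For $y\in\R_{>0}^l$ and $\alpha\in\Z^l$, write $y^\alpha=\prod_jy_j^{\alpha_j}$.

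\begin{defn}\label{defn:chart}
A \emph{chart} of dimension $l\le m$ is an injective analytic semialgebraic map $\phi:(0,4]^l\to A$ with the following properties.
\begin{enumerate}
\item For some $\alpha_0\in\Z^l$, the entries of $y^{-\alpha_0}x(\phi(y))$ are power series with coefficients in $\F$ that converge absolutely for $|y_j|\le4$.
\item The function $\|x\circ\phi\|$ is comparable to a monomial, and $h_i(\phi(y))\asymp y^{\beta_i}$ for some $\beta_i\in\Z^l$.
\item If $l=m$, then $\phi^*\mu\asymp y^\kappa\prod_j dy_j/y_j$ for some $\kappa\in\Z^m$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:charts}
There are finitely many charts $\phi$ such that the sets $\phi((0,1]^l)$ cover $A$.
\end{prop}

\begin{proof}
We use induction on $m$. A finite set is covered by charts of dimension $0$. In general, we may discard a semialgebraic subset of smaller dimension, and we may treat the pieces of a finite partition separately.

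By cell decomposition, we may therefore assume that $A$ is a connected Nash manifold, mapped diffeomorphically onto an open subset of $\R^m$ by $m$ of the coordinates, say $p_1,\dots,p_m$. Then $\mu=J\,|dp_1\wedge\dots\wedge dp_m|$, with $J$ positive and semialgebraic. We may also assume that $J$, $\|x\|$, the $h_i$ and the entries of $x$ are Nash functions. Replacing $A$ by their graph, we make all of them coordinate functions. The Zariski closure $Y$ of $A$ in projective space is an irreducible variety of dimension $m$ over $\F$.

Choose a proper closed subset $Z\subset Y$ over $\F$ containing the singular points, the points at infinity, and the zeros of $dp_1\wedge\dots\wedge dp_m$. We also require $Z$ to contain the zeros of each coordinate function, and of each polynomial in a description of $A$, unless it vanishes on all of $Y$. Then $A\setminus Z$ is open and closed in $(Y\setminus Z)(\R)$. By \cite{Hi}, there are a smooth projective variety $\tilde Y$ and a morphism $\pi:\tilde Y\to Y$, both over $\F$, such that $\pi$ is an isomorphism over $Y\setminus Z$ and $\pi^{-1}(Z)$ is a divisor with simple normal crossings.

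Let $p\in\tilde Y(\R)$. Near $p$ there are \'etale coordinates $z_1,\dots,z_m$, defined over $\F$, such that $z_1(p)=\dots=z_e(p)=0$ and the divisor is given by $z_1\cdots z_e=0$. They identify a complex neighborhood of $p$ with a polydisc about $z(p)$, and real points with real points. Choose a rational $R>0$ such that this polydisc has radius greater than $5R$. Choose $c\in\Q^m$ with $c_1=\dots=c_e=0$ and $|c_j-z_j(p)|<R$ for all $j$, and set $y=(z-c)/R$.

The point $p$ lies in the cube $|y_j|<1$. The point $y=0$ is defined over $\F$, because it is real and $z$ is \'etale. Hence a rational function over $\F$ that is regular at $y=0$ has Taylor coefficients in $\F$. Each non-zero coordinate function of $A$ has its zeros and poles on the divisor. It is therefore a monomial in $y_1,\dots,y_e$ times a function that is holomorphic and nowhere zero near the polydisc $|y_j|\le4$. The same is true of the coefficient of $dp_1\wedge\dots\wedge dp_m$.

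Each of the $2^m$ orthants of the real set $0<|y_j|\le4$ is connected and misses the divisor. So $\pi$ maps it injectively, either into $A$ or into the complement of $A$. After changes of sign, the orthants of the first kind are charts. Since $\tilde Y(\R)$ is compact, finitely many of the cubes $|y_j|<1$ cover it. The points of $A$ not yet covered lie in $Z$ or in the image of a hypersurface $y_j=0$. They form a set of smaller dimension.
\end{proof}

For the rest of this section and the next, fix a chart of dimension $l\ge1$, and write $x(y)$ for $x(\phi(y))$. Let $I=(1/2,1]^l$. For $y\in(0,1]^l$, the \emph{box} at $y$ is
\[
B_y=\{sy\mid s\in I\},\qquad\text{where }sy=(s_1y_1,\dots,s_ly_l).
\]
It is \emph{dyadic} if each $y_j$ is a power of $2$. The dyadic boxes partition $(0,1]^l$. The functions $\|x\|$ and $h_i$, and the density of $\phi^*\mu$, vary by at most a fixed factor on a box.

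\begin{prop}\label{prop:norm}
For each $1\le k\le n$, there are finitely many exponents $\alpha_i\in\Z^l$ and linear forms $\ell_i$ on $\bigwedge^k\R^n$, with coefficients in $\F$, such that
\[
N_y(w)=\max_i\,y^{\alpha_i}|\ell_i(w)|
\]
has the following properties, uniformly in $y\in(0,1]^l$ and $w\in\bigwedge^k\R^n$.
\begin{enumerate}
\item $|x(sy)w|\ll N_y(w)$ for all $s$ in $\Omega=\{s\in\C^l\mid 1/4<|s_j|<2\}$.
\item $\sup_{s\in b}|x(sy)w|\gg_b N_y(w)$ for each ball $b\subset(1/4,2)^l$.
\end{enumerate}
\end{prop}

\begin{proof}
Expand each coordinate of $x(y)w$ as a series $\sum_\alpha y^\alpha\ell_\alpha(w)$ over $\alpha\in\alpha_0+\Z_{\ge0}^l$. Each $\ell_\alpha$ is a linear form with coefficients in $\F$. Its norm is $\ll4^{-|\alpha-\alpha_0|}$, where $|\alpha-\alpha_0|$ is the sum of the entries.

Consider the elements $y^{\alpha-\alpha_0}\ell_\alpha$, for all $\alpha$ and all coordinates, in the Noetherian module $\R[y]\otimes(\bigwedge^k\R^n)^*$. The submodule that they generate is generated by finitely many of them, and these define the pairs $(\alpha_i,\ell_i)$. Comparing multidegrees shows that every $\ell_\alpha$ is a linear combination of those $\ell_i$ with $\alpha_i\le\alpha$ in each entry. There are only finitely many subsets of the $\ell_i$, so the coefficients can be taken to be $\ll4^{-|\alpha-\alpha_0|}$. Since $y^\alpha\le y^{\alpha_i}$ when $\alpha_i\le\alpha$, we get
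\[
y^\alpha|\ell_\alpha(w)|\ll4^{-|\alpha-\alpha_0|}N_y(w).
\]
On $\Omega$ we have $|s^\alpha|\ll2^{|\alpha-\alpha_0|}$, and summing over $\alpha$ proves (1). In particular, $N_y$ is a norm.

For $w\ne0$, the holomorphic functions
\begin{equation}\label{eq:Phi}
\Phi_{y,w}(s)=x(sy)w/N_y(w)
\end{equation}
are uniformly bounded on $\Omega$. Each has a coordinate with a Laurent coefficient of absolute value $1$, so its supremum on the torus $|s_j|=1$ is at least $1$. If (2) failed, Montel's theorem would give a non-zero limit function that vanishes on $b$. This is impossible, because $\Omega$ is connected and $b$ is open in $\R^l$.
\end{proof}

Set $T(y)=\|x(y)\|$. Taking $s=(1,\dots,1)$ in (1) and $b\subset I$ in (2) gives
\begin{equation}\label{eq:crude}
T(y)^{-k}|w|\ll N_y(w)\ll T(y)^k|w|.
\end{equation}

\section{Properties of the first minimum}\label{sec:properties}

For a non-zero subspace $U\subset\Q^n$, let
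\[
\tau_U(y)=\max\{y^{\alpha_i}\mid\ell_i(w_U)\ne0\}.
\]
Then $N_y(w_U)\asymp_U\tau_U(y)$, but not uniformly in $U$. The function $\tau_U$ depends only on $\dim U$ and on the set of $i$ with $\ell_i(w_U)\neq0$. So there are only finitely many such functions. Choose one subspace for each of them, and call the resulting finite set $\LL_\phi$. Define
\[
\rho(y)=\min_{U\ne0}N_y(w_U)^{1/\dim U},\qquad
\sigma(y)=\min_{U\ne0}\tau_U(y)^{1/\dim U}.
\]
The first minimum exists because $N_y$ is a norm and the $w_U$ are integral. The second is attained on $\LL_\phi$, so Proposition~\ref{prop:norm} gives
\begin{equation}\label{eq:sigma}
\lambda_{\LL_\phi}(x(sy))\ll\sigma(y)\quad\text{for all $s\in I$.}
\end{equation}
We first compare $\lambda_1$ with $\rho$, and then $\rho$ with $\sigma$.

\begin{prop}\label{prop:nondiv}
There is a $\theta>0$ such that, uniformly in $y$, in $w\ne0$ and in $\delta>0$,
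\begin{align}
\Leb\{s\in I\mid|x(sy)w|<\delta N_y(w)\}&\ll\delta^\theta,\label{eq:good}\\
\Leb\{s\in I\mid\lambda_1(x(sy))<\delta\rho(y)\}&\ll\delta^\theta.\label{eq:nondiv}
\end{align}
\end{prop}

\begin{proof}
Cover $I$ by finitely many balls $b$, centered in $I$ and so small that the closure of $8\cdot3^nb_\C$ lies in $\Omega$. By Proposition~\ref{prop:norm} and Theorem~\ref{thm:brudnyi}, the norms of the functions \eqref{eq:Phi} are $(C,\theta)$-good on $3^nb$, with $C$ and $\theta$ independent of $y$ and $w$. Their suprema on $b$ are at least a constant $c\in(0,1]$. This gives \eqref{eq:good}. It also shows that $s\mapsto x(sy)$ satisfies the hypotheses of Theorem~\ref{thm:km} with $\rho=c\rho(y)$. This gives \eqref{eq:nondiv} for $\delta\le c$, and for $\delta>c$ there is nothing to prove.
\end{proof}

\begin{prop}\label{prop:schmidt}
For every $\epsilon>0$ we have $\rho(y)\gg_\epsilon T(y)^{-\epsilon}\sigma(y)$ on $(0,1]^l$.
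\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of points $y^{(j)}$ such that, writing $T_j,\rho_j,\sigma_j,N_j$ for the values at $y^{(j)}$,
\begin{equation}\label{eq:contrary}
\rho_jT_j^{\epsilon}/\sigma_j\to0.
\end{equation}
By \eqref{eq:crude}, we have $T_j^{-1}\ll\rho_j\ll T_j$ and $\sigma_j\ll T_j$. Hence $T_j\to\infty$.

Let $U_j$ attain the minimum $\rho_j$, and set $w_j=w_{U_j}$. Passing to a subsequence, we may assume that all $U_j$ have the same dimension $k$. Then $N_j(w_j)=\rho_j^k$, and $|w_j|\ll T_j^{2k}$ by \eqref{eq:crude}. Let $W\subset\bigwedge^k\Q^n$ be a subspace of least dimension that contains $w_j$ for infinitely many $j$, and keep only those $j$. Then every proper subspace of $W$ contains $w_j$ for only finitely many $j$. Set $d=\dim W$. The implied constants below may depend on $W$, but not on $j$.

\emph{Step 1: the covolume of $W$.} After passing to a further subsequence and renumbering, we may assume that the weights $(y^{(j)})^{\alpha_i}$ are non-increasing in $i$ for every $j$. Go through the $\ell_i$ in order, and keep a form if its restriction to $W\otimes\R$ is independent of the earlier ones. Since $N_j$ is a norm, we keep $d$ forms $\ell_{i_1},\dots,\ell_{i_d}$. Let $\Delta_j$ be the product of their weights.

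Let $e_1,\dots,e_d$ be the dual basis of $W\otimes\R$. If $i<i_a$, then $\ell_i(e_a)=0$, and so $N_j(e_a)\ll(y^{(j)})^{\alpha_{i_a}}$. By Proposition~\ref{prop:norm} and Hadamard's inequality, for every $s\in I$,
\begin{equation}\label{eq:covol}
\text{the lattice }x(sy^{(j)})\bigl(W\cap\textstyle\bigwedge^k\Z^n\bigr)\text{ has covolume}\ll\Delta_j.
\end{equation}
We claim that
\begin{equation}\label{eq:Delta}
\Delta_j\le\rho_j^{kd}\,T_j^{\epsilon}\quad\text{for all large $j$.}
\end{equation}
Otherwise, for infinitely many $j$,
\[
\prod_{a=1}^d|\ell_{i_a}(w_j)|\le\frac{\rho_j^{kd}}{\Delta_j}<T_j^{-\epsilon}\le|w_j|^{-\epsilon/3k}.
\]
If $d=1$, this is impossible, because $|\ell_{i_1}|$ is bounded below on the non-zero integral points of $W$ while $T_j\to\infty$. If $d\ge2$, apply Theorem~\ref{thm:schmidt} in an integral basis of $W$, with a slightly smaller exponent. It places $w_j$ in one proper subspace of $W$ for infinitely many $j$, contrary to the choice of $W$. This proves \eqref{eq:Delta}.

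\emph{Step 2: a fixed subspace of $\Q^n$.} Let $E\subset\Q^n$ be the span of the contractions of elements of $W$ by $k-1$ rational linear forms on $\Q^n$. It is non-zero and does not depend on $j$. By Proposition~\ref{prop:nondiv}, there are $s^{(j)}\in I$ such that $x_j=x(s^{(j)}y^{(j)})$ satisfies
\begin{equation}\label{eq:choice}
\lambda_1(x_j)\gg\rho_j\quad\text{and}\quad|x_jE|\gg N_j(w_E).
\end{equation}
Measure lengths in $\R^n$, its dual and its exterior powers by the norm $v\mapsto|x_jv|$.

By transference, there are independent integral linear forms $\xi_1,\dots,\xi_n$ of length $\ll1/\rho_j$. A non-zero element of $\bigwedge^k\Z^n$ pairs to a non-zero integer with a product of $k$ of them, so its length is $\gg\rho_j^k$. Now apply Minkowski's second theorem to the lattice in \eqref{eq:covol}. By \eqref{eq:Delta}, the space $W$ is spanned by integral vectors of length
\[
\ll\Delta_j\,\rho_j^{-k(d-1)}\le\rho_j^k\,T_j^\epsilon.
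\]
Contract these vectors by $k-1$ of the $\xi_i$ in all possible ways. We obtain integral vectors of length $\ll\rho_jT_j^\epsilon$ that span $E$. Hence $|x_jE|\ll(\rho_jT_j^\epsilon)^{\dim E}$. Since $E$ is fixed, \eqref{eq:choice} gives
\[
\sigma_j^{\dim E}\le\tau_E(y^{(j)})\ll N_j(w_E)\ll|x_jE|\ll(\rho_jT_j^\epsilon)^{\dim E}.
\]
This contradicts \eqref{eq:contrary}.
\end{proof}

Combining \eqref{eq:nondiv} with Proposition~\ref{prop:schmidt} gives the estimate that we use from now on.

\begin{prop}\label{prop:box}
For every $\epsilon>0$, uniformly in $y\in(0,1]^l$ and $\delta>0$,
\[
\Leb\{s\in I\mid\lambda_1(x(sy))<\delta\,T(y)^{-\epsilon}\sigma(y)\}\ll_\epsilon\delta^\theta.
\]
The exponent $\theta>0$ does not depend on $\epsilon$.
\end{prop}

\section{The flag}\label{sec:flag}

\begin{thm}\label{thm:flag}
For every family of lattices of rank $n$, there are a finite set $\LL$ of non-zero subspaces of $\Q^n$ and constants $C,\theta>0$ such that
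\[
\mu\{p\in A(t,2)\mid x(p)\text{ is not $(\LL,t_1^{-\epsilon})$-regular}\}\ll_\epsilon t_1^{-\theta\epsilon}\,\mu(A(t,C))
\]
for every $\epsilon>0$ and every $t\in\R^r_{>0}$ with $t_1\ge1$.
\end{thm}

\begin{proof}
The case of a finite set $A$ is trivial, so assume $m\ge1$. Choose charts as in Proposition~\ref{prop:charts}. Those of dimension less than $m$ have null image. Let $\LL'$ be the union of the sets $\LL_\phi$ over the charts of dimension $m$.

Let $B_y$ be a dyadic box in one of these charts whose image meets $A(t,2)$. Then its image lies in $A(t,C)$ for a fixed $C$, and $T(y)\ll t_1$. By \eqref{eq:sigma}, a point of the box with $\lambda_1(x)<t_1^{-\epsilon}\lambda_{\LL'}(x)$ satisfies
\[
\lambda_1(x)\ll_\epsilon t_1^{-\epsilon/2}\,T(y)^{-\epsilon/2}\sigma(y).
\]
By Proposition~\ref{prop:box}, such points carry a proportion $\ll_\epsilon t_1^{-\theta\epsilon/2}$ of the $\mu$-measure of the box. The dyadic boxes of one chart have disjoint images, and there are finitely many charts. Summing, and renaming $\theta$, we get
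\begin{equation}\label{eq:first}
\mu\{p\in A(t,2)\mid\lambda_1(x(p))<t_1^{-\epsilon}\lambda_{\LL'}(x(p))\}\ll_\epsilon t_1^{-\theta\epsilon}\mu(A(t,C)).
\end{equation}

We finish by induction on $n$. For each proper subspace $U\in\LL'$, identify $\Z^n/(U\cap\Z^n)$ with $\Z^{n-\dim U}$, and write $\bar v$ for the class of $v$. Let $x_U$ be the positive definite symmetric matrix such that
\[
|x_U\bar v|=\dist(xv,\,x(U\otimes\R))\quad\text{for all $v\in\R^n$.}
\]
It depends semialgebraically on $p$, and $\|x_U\|\ll\|x\|$. Moreover, $|x_U(U'/U)|=|xU'|/|xU|$ for $U'\supset U$. So $x_U$, with the same $h_i$ and $\mu$, is a family of smaller rank. The induction hypothesis gives a finite set $\LL_U$ of subspaces of $\Q^n/U$. Let $\LL$ consist of $\LL'$ and the preimages in $\Q^n$ of the members of all the $\LL_U$.

Remove from $A(t,2)$ the set in \eqref{eq:first} and the exceptional sets of the finitely many families $x_U$. Their union satisfies the required bound. At a remaining point, choose $U_1\in\LL'$ attaining $\lambda_{\LL'}(x)$. The condition of Definition~\ref{defn:regular} then holds for $i=1$. If $U_1\ne\Q^n$, the preimage of a flag for $x_{U_1}$ supplies the other subspaces and the other conditions.
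\end{proof}

Take $x$ to be the inclusion of $A$ in $\GL_n(\R)$, with $r=1$ and $h_1=\|x\|$. After halving $\theta$ to absorb the constant, Theorem~\ref{thm:flag} and \eqref{eq:minima} give part (1) of the Main Result. Notice that the conclusion remains true if $\LL$ is enlarged.

\section{Arithmetic groups}\label{sec:arithmetic}

\subsection{Distance to the spine}
The next theorem is part (2) of the Main Result.

\begin{thm}\label{thm:distance}
Let $A\subset G$ be semialgebraic. Cover $A$ by finitely many charts, and let $\LL$ be a finite set containing $\LL_\phi$ for each chart $\phi$ of positive dimension. The following are equivalent.
\begin{enumerate}
\item $A$ contains a sequence $g_j\to\infty$ with $\|g_j\|_\Gamma=\|g_j\|^{o(1)}$.
\item $A$ contains a sequence $g_j\to\infty$ with $|g_jU|\ge\|g_j\|^{-o(1)}$ for all $U\in\LL$.
\end{enumerate}
\end{thm}

\begin{proof}
Since $\Gamma\subset\SL_n(\Z)$, we have $|\gamma U|\ge1$ for all $\gamma\in\Gamma$ and all $U$. Hence $|gU|\ge\|g\|_\Gamma^{-n}$, and (1) implies (2).

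Assume (2). After passing to a subsequence, $g_j$ lies in the image of a box $B_{y^{(j)}}$ in a fixed chart of positive dimension. By \eqref{eq:sigma}, $\sigma(y^{(j)})\ge\|g_j\|^{-o(1)}$. By Proposition~\ref{prop:schmidt}, the same holds for $\rho(y^{(j)})$. By \eqref{eq:nondiv}, the image of the box contains a point $g_j'\in A$ with $\lambda_1(g_j')\gg\rho(y^{(j)})$. Since $\|g_j'\|\asymp\|g_j\|$, Lemma~\ref{lem:mahler} shows that the sequence $g_j'$ satisfies (1).
\end{proof}

Now suppose that $G$ has $\Q$-rank $1$, and let $\{f_P\}$ be a $\Gamma$-invariant family of exhaustion functions as in \cite{Ya}. We recall three standard facts \cite{Bo,Sa}. For large $M$, the horoballs $\{f_P>M\}$ are pairwise disjoint, and $\Gamma$ acts cocompactly on the complement of their union. The functions $\log f_P$ have a common Lipschitz constant. The $f_P$ have a common upper bound on each $\Gamma$-orbit.

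\begin{thm}\label{thm:rankone}
Let $G$ have $\Q$-rank $1$, and let $A\subset G$ be semialgebraic, with $h_1(g)=\|g\|$ and $\mu$ as in Definition~\ref{defn:family}. There are a finite set $\Par_A$ of rational parabolic subgroups and $C,\theta>0$ such that, for every $\epsilon>0$ and $T\ge1$,
\[
\mu\{g\in A(T,2)\mid f_P(g^{-1}K)\ge T^\epsilon\text{ for some }P\notin\Par_A\}\ll_\epsilon T^{-\theta\epsilon}\mu(A(T,C)).
\]
\end{thm}

\begin{proof}
Let $\LL$ be given by Theorem~\ref{thm:flag}. Choose an inner product on $\R^n$ for which $G$ is self-adjoint and $K$ is orthogonal, and write $|\cdot|'$ for the resulting norms. For $U\in\LL$, the function $g^{-1}K\mapsto(|gw_U|')^2$ is a positive sum of exponentials along each geodesic of $D$. So its sublevel sets are connected. By Minkowski's theorem, $\lambda_1(g)$ is small on a small sublevel set. Such a set therefore lies in the union of the horoballs, and hence in a single one. If all the sublevel sets are non-empty, call the corresponding subgroup $P(U)$. Let $\Par_A$ be the set of these subgroups.

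We may assume that $T$ is large in terms of $\epsilon$. Suppose $f_P(g^{-1}K)\ge T^\epsilon$. The facts recalled above and Lemma~\ref{lem:mahler} give $\lambda_1(g)\ll T^{-2c\epsilon}$ for a fixed $c>0$. If $g$ is $(\LL,T^{-c\epsilon})$-regular, then \eqref{eq:minima} gives $|gU_1|\ll T^{-c\epsilon}$, and so $P=P(U_1)\in\Par_A$. The result now follows from Theorem~\ref{thm:flag}.
\end{proof}

\subsection{Counting}

\begin{defn}
A positive semialgebraic function $h$ on $G$ is \emph{moderate} if there is a $C$ such that $h(bg)\le C\|b\|^Ch(g)$ for all $b,g\in G$.
\end{defn}

The functions listed in Section~\ref{sec:intro} are moderate. Fix moderate functions $h_1,\dots,h_r$ with $h_1(g)=\|g\|$, and let $\vol$ denote Haar measure. For $a\in\R^r$ and a finite set $\LL$ of subspaces, set
\begin{align*}
\mathcal N(a,T)&=\#\{\gamma\in\Gamma\mid h_i(\gamma)\le T^{a_i}\text{ for all }i\},\\
\mathcal V(a,T)&=\vol\{g\in G\mid h_i(g)\le T^{a_i}\text{ for all }i,\ \ |gU|\ge\tfrac12\text{ for all }U\in\LL\}.
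\end{align*}

\begin{thm}\label{thm:count}
There are a finite set $\LL$ and a finite arrangement of rational hyperplanes in $\R^r$ such that on each open chamber one of the following holds.
\begin{enumerate}
\item For every $a$ in the chamber, $\mathcal N(a,T)=\mathcal V(a,T)=0$ for all large $T$.
\item There is a linear form $\psi$ with rational coefficients such that, for every $a$ in the chamber,
\[
\lim_{T\to\infty}\frac{\log\mathcal N(a,T)}{\log T}=\lim_{T\to\infty}\frac{\log\mathcal V(a,T)}{\log T}=\psi(a).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Haar measure is given by an algebraic differential form. So $A=G$, the inclusion into $\GL_n(\R)$, the $h_i$ and $\mu=\vol$ form a family of lattices. Apply Proposition~\ref{prop:charts}, keep the charts of dimension $m=\dim G$, and let $\LL$ be the union of their sets $\LL_\phi$.

In such a chart, the image of $B_y$ has volume $\asymp y^\kappa$. Since $h_1\ge1$, no entry of $\beta_1$ is positive. If an entry of $\beta_1$ is zero, then the same entry of $\kappa$ is positive, because bounded subsets of $G$ have finite volume. Hence, for some $C_0$,
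\begin{equation}\label{eq:tail}
y^\kappa\le y^{C_0\beta_1}\,y_1\cdots y_m\quad\text{on $(0,1]^m$.}
\end{equation}

Write $y_j=T^{-\omega_j}$ with $\omega\in\R^m_{\ge0}$. Then $\tau_U(y)=T^{u_U(\omega)}$, where $u_U$ is the maximum of finitely many integral linear forms. For $\eta\ge0$, let $\psi_\eta(a)$ be the supremum of $-\ip{\kappa}{\omega}$ over all the charts and all $\omega\in\R^m_{\ge0}$ satisfying
\begin{equation}\label{eq:program}
-\ip{\beta_i}{\omega}\le a_i+\eta\ \text{ for all $i$},\qquad u_U(\omega)\ge-\eta\ \text{ for all $U\in\LL$.}
\end{equation}
Set $\psi_\eta(a)=-\infty$ if there is no such $\omega$, and set $\psi=\psi_0$.

Thus $\psi_\eta(a)$ is the largest of the values of finitely many linear programs with rational coefficients. Each is bounded above, by \eqref{eq:tail}. The right-hand sides for which such a program is feasible form a closed rational polyhedral cone, and on this cone its value is continuous and piecewise linear over $\Q$. Therefore $\psi_\eta(a)\to\psi(a)$ as $\eta\to0$, and if $\psi(a)=-\infty$ then $\psi_\eta(a)=-\infty$ for small $\eta$. Moreover, there is a rational hyperplane arrangement on each of whose open chambers $\psi$ is either $-\infty$ or a rational linear form.

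We prove three inequalities, for all $a$ and all $\eta>0$. Write $\one=(1,\dots,1)$.

\emph{Upper bound for $\mathcal V$.} Suppose that the image of a dyadic box meets the set defining $\mathcal V(a,T)$. Then $y^{\beta_i}\ll T^{a_i}$ for all $i$. By Proposition~\ref{prop:norm}, $\tau_U(y)\gg1$ for all $U\in\LL$. So \eqref{eq:program} holds once $T$ is large. If $\psi(a)=-\infty$, there are no such boxes, and $\mathcal V(a,T)=0$ for large $T$. In general, each such box has volume $\ll T^{\psi_\eta(a)}$. For any $M$, there are $\ll_M(\log T)^m$ dyadic boxes with $y_1\cdots y_m\ge T^{-M}$. By \eqref{eq:tail}, the others contribute $\ll T^{C_0a_1-M/2}$ in total. Letting $M\to\infty$ and $\eta\to0$ gives
\begin{equation}\label{eq:upper}
\limsup_{T\to\infty}\frac{\log\mathcal V(a,T)}{\log T}\le\psi(a).
\end{equation}

\emph{Upper bound for $\mathcal N$.} Choose a neighborhood $O$ of the identity such that the sets $O\gamma$ are disjoint and $\|b\|^n\le2$ on $O$. For $g=b\gamma\in O\gamma$, we have $|gU|\ge1/2$ for every $U$, and $h_i(g)\ll h_i(\gamma)$. Hence
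\begin{equation}\label{eq:compare}
\mathcal N(a,T)\ll\mathcal V(a+\eta\one,T)\quad\text{for large $T$.}
\end{equation}

\emph{Lower bound for $\mathcal N$.} Suppose $\psi(a-\eta\one)>-\infty$, and choose a chart and an $\omega$ that attain this value. Take a box $B_y$ with $y_j=T^{-\omega_j}$. Its image has volume $\gg T^{\psi(a-\eta\one)}$, and $h_i\ll T^{a_i-\eta}$ on it. Since $\LL\supset\LL_\phi$, we have $\sigma(y)\ge1$.

Let $\epsilon>0$. Since $T(y)\ll T^{a_1}$, Proposition~\ref{prop:box} shows that $\lambda_1(g)\gg_\epsilon T^{-\epsilon}$ on a fixed positive proportion of the image. By Lemma~\ref{lem:mahler}, each such $g$ equals $b\gamma$ with $\gamma\in\Gamma$ and $\|b\|\ll_\epsilon T^{n\epsilon}$. The $h_i$ are moderate, so $h_i(\gamma)\le T^{a_i}$ when $\epsilon$ is small in terms of $\eta$ and $T$ is large. By \eqref{eq:tail}, the ball $\|b\|\le R$ has volume $\ll R^{C_0}$. So a single $\gamma$ accounts for a set of volume $\ll_\epsilon T^{C_0n\epsilon}$. Letting $\epsilon\to0$ gives
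\begin{equation}\label{eq:lower}
\liminf_{T\to\infty}\frac{\log\mathcal N(a,T)}{\log T}\ge\psi(a-\eta\one).
\end{equation}

Let $a$ lie in an open chamber. If $\psi=-\infty$ there, the vanishing of $\mathcal V$ and \eqref{eq:compare} give (1). Otherwise, apply \eqref{eq:upper}, \eqref{eq:compare} and \eqref{eq:lower} at $a$ and $a\pm\eta\one$. They place the upper and lower limits of both quotients in (2) between $\psi(a-2\eta\one)$ and $\psi(a+\eta\one)$. Since $\psi$ is continuous at $a$, this gives (2).
\end{proof}

\section{Examples}\label{sec:examples}

We compare the results with known cases and show that the hypotheses are needed.

\subsection{The modular group}
For $t\ge1$ and $\xi\in\R$, let
\[
g(t,\xi)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix}\begin{pmatrix}1&-\xi\\0&1\end{pmatrix},
\qquad\text{so that}\quad g(t,\xi)\begin{pmatrix}p\\q\end{pmatrix}=\begin{pmatrix}t(p-\xi q)\\ q/t\end{pmatrix}.
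\]

First fix an irrational $\xi$. The curve $g(t,\xi)$ corresponds to a geodesic ray ending at $\xi$. Every rational line $U$ has $|g(t,\xi)U|\asymp_U t$. So for large $t$, the flag in part (1) of the Main Result can only be $0\subset\Q^2$. Since $\lambda_1$ changes by a bounded factor when $t$ doubles, part (1) says that $\lambda_1(g(t,\xi))\gg_\epsilon t^{-\epsilon}$ for all $t$. For algebraic $\xi$, this is Roth's theorem. For a Liouville number $\xi$ it is false. So the Main Result fails for semialgebraic sets over $\R$.

Next consider the curve $g(t,t)$, whose norm is $\asymp t^2$. Every rational line has $|g(t,t)U|\gg_U t$, so again only the trivial flag can occur for large $t$ and $\epsilon<1/2$. Thus $\lambda_1(g(t,t))\ge t^{-\epsilon}$ for all but a polynomially small proportion of the $t$ in a large dyadic interval. However, $\lambda_1(g(t,t))\le1/t$ for every integer $t$. This curve makes excursions of linear depth into infinitely many tiles, and so the exceptional set cannot be removed.

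Finally, take $h_2(g)=|gv|$ in Theorem~\ref{thm:count}, with $a=(1,a_2)$ and $-1<a_2<0$. The region $\|g\|\le T$, $|gv|\le T^{a_2}$ has volume $\asymp T^{1+a_2}$ for every $v\neq0$. If $v$ is algebraic with irrational slope, the conditions $|gU|\ge1/2$ do not change this order of magnitude, and the growth exponent for $\SL_2(\Z)$ is $1+a_2$. If $v$ is rational, the region contains no point of $\SL_2(\Z)$ for large $T$.

\subsection{Diagonal flows}
Let $M\subset\GL_n(\R)$ be a relatively compact semialgebraic set. Let $A$ be the set of pairs $(d,L)$, where $d$ is a positive diagonal matrix and $L\in M$, and set $x(d,L)=dL$. Take the $h_i$ to be $\|d\|$ and the entries of $d$. Take $\mu$ to be the product of Haar measure and Hausdorff measure.

Multiplying the entries of $d$ by bounded factors changes the constant in Definition~\ref{defn:regular} by a bounded factor. Theorem~\ref{thm:flag} and the Borel--Cantelli lemma therefore give the following. For almost every $L\in M$ and every $\epsilon>0$, the matrix $dL$ is $(\LL,\|d\|^{-\epsilon})$-regular whenever $\|d\|$ is large. For semialgebraic $M$, this recovers the description of the successive minima in \cite{BdS}. When $M$ is a point, it is the parametric subspace theorem \cite{FW}.

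\subsection{Bianchi and Picard modular groups}
Write the points of hyperbolic $3$-space as $(z,y)\in\C\times\R_{>0}$. Let $Z\subset\C$ be a real algebraic curve over $\F$, possibly singular, and let $0<c<1$ be rational. The surface $\dist(z,Z)=y^c$ is semialgebraic. It approaches $Z$ tangentially to the boundary, so it is not swept out by geodesic rays ending on $Z$. Theorem~\ref{thm:rankone} applies to its preimage in $\SL_2(\C)$ and any Bianchi group. Apart from a polynomially small proportion of its points, the surface enters only finitely many tiles to linear depth. The same holds for a Picard modular group and any semialgebraic subset of the complex $2$-ball.

\end{document}
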